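\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\Rr}{{\mathbb{R}}}
\newcommand{\Zz}{{\mathbb{Z}}}
\newcommand{\Tt}{{\mathbb{T}}}
\newcommand{\Ll}{{\mathcal{L}}}
\newcommand{\Ss}{{\mathcal{S}}}
\newcommand{\Hh}{{\mathcal{H}}}
\newcommand{\Yy}{{\mathcal{Y}}}
\newcommand{\Gg}{{\mathcal{G}}}
\newcommand{\Aa}{{\mathcal{A}}}
\newcommand{\Bb}{{\mathcal{B}}}
\newcommand{\bX}{{\bf X}}
\newcommand{\bY}{{\bf Y}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bdX}{\dot{\bf X}}
\newcommand{\bdY}{\dot{\bf Y}}
\newcommand{\bdZ}{\dot{\bf Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SDiff}{\operatorname{SDiff}}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{teo}{Theorem}
\newtheorem{df}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
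\newtheorem{pro}{Proposition}

\begin{document}

\title{Generic existence of minimizing geodesics\\ for incompressible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Arnold's problem of joining two configurations of an incompressible
fluid by a path of least action. This problem may have no solution, even in the
completed configuration space of all volume-preserving maps. We prove that such
data are exceptional. On the cube and on the torus, every configuration is
joined to a generic one by a unique minimizing geodesic in that space, and all
minimizing sequences converge strongly to it. Genericity holds among
volume-preserving maps for the $L^2$ topology and among volume-preserving
homeomorphisms for the uniform topology. We also show that every minimizer of
Brenier's relaxed problem is a limit of minimizing geodesics. The proofs use a
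random variable formulation and need no regularity of the
pressure.
\end{abstract}

\section{Introduction}
\label{intro}

The motions of an ideal incompressible fluid in a container $D$ are the
geodesics, for the $L^2$ metric, of the group $\SDiff(D)$ of volume-preserving
diffeomorphisms (see \cite{Arnold} and \cite{EM}). A basic question is whether
two configurations can be joined by a shortest path. For accounts of this
question, see \cite{AF09, Br13}. Throughout, $D$ is the cube $[0,1]^d$ or the
torus $\Tt^d=\Rr^d/\Zz^d$, and $\Ss$ is the set of Borel maps of $D$ that
preserve the Lebesgue measure, with the $L^2$ distance. For the cube of
dimension $d\geq 3$, $\Ss$ is the completion of $\SDiff(D)$ for the geodesic
distance \cite{Sh85, Sh94}. The problem is the following:
\begin{equation}
\label{arnold}
\begin{cases}
\text{minimize } \displaystyle A(g)=\frac12\int_0^1\!\!\int_D|\partial_t g(t,x)|^2\,dx\,dt,\\[2mm]
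g(t,\cdot)\in\Ss\ \text{ for all } t\in[0,1],\\
g(0,\cdot)=g_0,\quad g(1,\cdot)=g_1.
\end{cases}
\end{equation}
The configurations $g_0,g_1\in\Ss$ are given, and a solution $g$ is called a
\emph{minimizing geodesic}.

The known existence results concern small or special data. Ebin and Marsden
\cite{EM} treated diffeomorphisms that are close in a Sobolev norm of high
order. Brenier \cite{Br89} proved that a smooth solution of the Euler equations
is minimizing if its pressure satisfies $D^2p\leq\pi^2 I$, and he gave a
nonsmooth self-similar solution in \cite{Br13}. In the large, the results are
negative. Shnirelman \cite{Sh85} found diffeomorphisms of $[0,1]^3$ that are not
joined to the identity by a shortest path in $\SDiff(D)$. Completing the space
does not repair this: \eqref{arnold} has no solution for $g_0=\id$ and
$g_1(x)=(1-x_1,x_2,x_3)$, see \cite{Br89, Br13}. Uniqueness fails as well
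\cite{Br89, BFS, Gw}. Accordingly, the global theory has been developed for
Brenier's relaxed problem \cite{Br89, Br99, AF09}, in which a fluid particle may
split among many trajectories. Its solutions are, in general, not paths of maps.

The Hopf--Rinow theorem can also fail on a complete Riemannian manifold modeled
on a Hilbert space. There, Ekeland \cite{Ek} proved that every point is joined to
a generic point by a unique minimizing geodesic. His theorem does not cover
fluids, because $\SDiff(D)$ is not complete and $\Ss$ is not a smooth manifold;
see also Brenier's lecture \cite{Br14}. To our knowledge, it was not even known
whether \eqref{arnold} is solvable for a dense set of data. Our main result is
that Ekeland's conclusion holds for \eqref{arnold}. Let $\Hh$ be the group of
volume-preserving homeomorphisms of $D$, with the topology of uniform
convergence.

\begin{teo}
\label{main}
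Let $\Yy=\Ss$ and $d\geq1$, or $\Yy=\Hh$ and $d\geq 2$. For every $g_0\in\Ss$,
there exists a dense $G_\delta$ subset $\Gg$ of $\Yy$ such that the following
holds for each $g_1\in\Gg$.
\begin{enumerate}[label=(\roman*)]
\item\label{i} Problem \eqref{arnold} has exactly one solution $g$.
\item\label{ii} The path $g$ solves the relaxed problem \eqref{relaxed} for the
joint law of $(g_0,g_1)$, and every solution of that problem has the same law
as $g$.
\item\label{iii} Let $g^n$ be paths in $\Ss$ with $g^n(0)\to g_0$ and
$g^n(1)\to g_1$ in $L^2$, and with $\limsup A(g^n)\leq A(g)$. Then
\[
\int_D\max_{t\in[0,1]}\dist(g^n,g)^2\,dx+
\int_0^1\!\!\int_D|\partial_tg^n-\partial_tg|^2\,dx\,dt\to0.
\]
\end{enumerate}
\end{teo}

In particular, Shnirelman's diffeomorphisms and Brenier's reflection are uniform
limits of volume-preserving homeomorphisms for which \eqref{arnold} is well
posed. The geodesics lie in $\Ss$; we do not claim that $g(t,\cdot)$ is
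invertible at intermediate times.

Our approach has points in common with the work of Gomes and Voskanyan \cite{GV} on
deterministic mean-field games. They describe the population by a path of random
variables, so that two solutions can be compared trajectory by trajectory. They
also use the semiconcavity of the value function to show that optimal
trajectories do not collide. A fluid is a game of this kind, in which the
particles interact through the pressure. However, semiconcavity in
\cite{GV} comes from bounds on second derivatives of the cost, whereas the
general estimate for the pressure in \cite{AF08} is only in
$L^2_{loc}((0,1);BV_{loc})$. We work with the least action of the whole
population, as a function of the terminal random variable. This function is
semiconcave along independent random translations. We bound the probability of a
collision by the defect in this semiconcavity inequality. Then we show that a
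uniformly small perturbation of the data makes the defect small enough at many
scales at once.

Several ingredients are borrowed. Translating a minimizer to estimate its
velocity is due to Brenier \cite{Br99}, and averaging the velocities of
particles with the same label underlies the equivalence of models in
\cite{AF09}. The heat flow was applied to generalized flows in \cite{Lav}. Our
summation over dyadic scales is a variant of the logarithmic estimates in
\cite{CDL, CJ}, and the choice of the perturbation is related to Struwe's
monotonicity trick \cite{St}. We also rely on Baradat's H\"older estimate for the
least action \cite{Ba}.

The paper is organized as follows. In Section \ref{formulation}, we write the
relaxed problem in terms of random variables and reduce Theorem \ref{main} to the
absence of branching. Section \ref{collisions} contains the semiconcavity and
collision estimates. We prove Theorem \ref{main} in Section \ref{exist}. In
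Section \ref{restr}, we show that \eqref{arnold} is well posed whenever a relaxed
minimizer can be prolonged (Theorem \ref{prolong}), and that every relaxed
minimizer is a limit of minimizing geodesics (Theorem \ref{limit}). Section
\ref{final} discusses what remains open.

\section{Two formulations of the least action problem}
\label{formulation}

We denote by $\lambda$ the Lebesgue measure on $D$ and by $\dist$ the flat
distance. The space $\Ss$ is complete for the metric $\|\dist(g,h)\|_{L^2}$. The
topology of $\Hh$ is given by the complete metric
$\sup\dist(g,h)+\sup\dist(g^{-1},h^{-1})$. Thus, Baire's theorem applies to
both spaces. The letter $C$ stands for constants that depend only on $d$.

A path $g$ in $\Ss$ with $A(g)<\infty$ has a representative for which
$t\mapsto g(t,x)$ is absolutely continuous for almost every $x$. Hence, it is a
random trajectory on the probability space $(D,\lambda)$. The relaxed problem is
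obtained by allowing any probability space.

\subsection{Flows as paths of random variables}

We write $\Ll(X)$ for the law of a random variable $X$, and we enlarge the
probability space whenever independent variables are needed. A \emph{plan} is a
probability measure on $D\times D$ whose two marginals are $\lambda$. Plans
carry the weak topology, which is metrized by the Wasserstein distance $W_2$.

\begin{df}
A flow is a random absolutely continuous path $\bX\colon[0,1]\to D$ such that
$\Ll(\bX(t))=\lambda$ for all $t$ and
\[
A(\bX)=\frac12E\int_0^1|\bdX|^2dt<\infty .
\]
The plan of $\bX$ is $\Ll(\bX(0),\bX(1))$.
\end{df}

For a plan $\gamma$, Brenier's relaxed problem is
\begin{equation}
\label{relaxed}
\Aa(\gamma)=\inf\{A(\bX):\ \bX\text{ is a flow with plan }\gamma\}.
\end{equation}
A flow that attains the infimum is a \emph{minimizer for $\gamma$}. We use the
following known results.
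\begin{enumerate}[label=\Alph*)]
\item\label{R1} (\cite{Br89}) Every plan has a minimizer, and $\Aa\leq C$.
\item\label{R2} (\cite[Theorem 1]{Ba}) With $\beta=1/(d+3)$, all plans
$\gamma,\gamma'$ satisfy
\[
|\Aa(\gamma)-\Aa(\gamma')|\leq C\,W_2(\gamma,\gamma')^{\beta}.
\]
\item\label{R3} (Superposition principle, \cite[Theorem 8.2.1]{AGS}) Let
$(\mu_t)_{t\in[0,1]}$ be a weakly continuous curve of probability measures on
$\Rr^m$ that solves $\partial_t\mu+\div(B\mu)=0$, where $B$ is Borel and
$\int_0^1\!\int|B|^2d\mu_t\,dt<\infty$. Then there is a random absolutely
continuous path that solves $\dot\omega=B(t,\omega)$ and has law $\mu_t$ at each
time $t$.
\end{enumerate}

Result \ref{R2} is stated in \cite{Ba} for the torus. To pass to the cube, let
$\Pi\colon\Rr^d\to[0,1]^d$ be the folding map,
$\Pi(z)_i=\min_{j\in\Zz}|z_i-2j|$. Let $S$ be a diagonal matrix of independent
fair signs, independent of all other variables. If $\bX$ is a flow in the cube
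with plan $\gamma$, then $S\bX$ is a flow in $\Rr^d/2\Zz^d$, for the normalized
volume, with the same action. Its plan $\hat\gamma$ depends only on $\gamma$.
Conversely, $\Pi$ sends flows with plan $\hat\gamma$ to flows with plan $\gamma$
and does not increase the action. Hence, $\Aa(\gamma)=\Aa(\hat\gamma)$. Since
$W_2(\hat\gamma,\hat\gamma')\leq W_2(\gamma,\gamma')$, \ref{R2} holds on the
cube.

The sets $\{\int_0^1|\dot\omega|^2\leq R\}$ are compact in $C([0,1];D)$.
Therefore, flows with bounded action are tight, their limits in law are flows,
and $A$ is lower semicontinuous. Together with \ref{R2}, this gives:
\begin{enumerate}[label=\Alph*),start=4]
\item\label{R4} If $\gamma_n\to\gamma$ and $\bX_n$ is a minimizer for $\gamma_n$,
then $(\bX_n)$ is tight, and each of its limit points in law is a minimizer for
$\gamma$.
\end{enumerate}

\subsection{Branching}

We define the \emph{branching} of a plan $\gamma$ by
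\[
\Bb(\gamma)=\sup\ E\max_{t\in[0,1]}\dist(\bX(t),\bX'(t)).
\]
The supremum is over all pairs of minimizers for $\gamma$, defined on a common
probability space, such that $\bX(0)=\bX'(0)$ and $\bX(1)=\bX'(1)$ a.s.

\begin{lemma}
\label{usc}
The function $\Bb$ is upper semicontinuous.
\end{lemma}
\begin{proof}
Let $\gamma_n\to\gamma$, and let $(\bX_n,\bX_n')$ attain $\Bb(\gamma_n)$ up to
$1/n$. These pairs are tight. By \ref{R4}, each limit point in law is a pair of
minimizers for $\gamma$, and their endpoints agree. The claim follows because
$\max_t\dist$ is a bounded continuous function of the pair of paths.
\end{proof}

\begin{lemma}
\label{reduction}
Let $g_0,g_1\in\Ss$ and $\gamma=\Ll(g_0,g_1)$. If $\Bb(\gamma)=0$, then
statements \ref{i}--\ref{iii} of Theorem \ref{main} hold. Moreover, for any plan
$\gamma$ with $\Bb(\gamma)=0$, all minimizers have the same law.
\end{lemma}
\begin{proof}
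Let $\gamma$ be any plan with $\Bb(\gamma)=0$, and let $\eta,\eta'$ be the laws of
two minimizers. Disintegrate them with respect to the endpoints as
$\eta^{x,y}$ and $\eta'^{\,x,y}$. Draw $(x,y)$ according to $\gamma$, and then
draw $\bX$ and $\bX'$ independently according to $\eta^{x,y}$ and
$\eta'^{\,x,y}$. Since $\Bb(\gamma)=0$, we have $\bX=\bX'$ a.s. Thus, for
$\gamma$-a.e. $(x,y)$, the two conditional laws are the same Dirac mass. In other
words, there is a Borel map $\Phi\colon D\times D\to C([0,1];D)$ such that every
minimizer satisfies
\begin{equation}
\label{graph}
\bX=\Phi(\bX(0),\bX(1))\quad\text{a.s.}
\end{equation}
This proves the last claim.

Now let $\gamma=\Ll(g_0,g_1)$ and set $g(\cdot,x)=\Phi(g_0(x),g_1(x))$. On
$(D,\lambda)$, this random path has law $\eta$. Hence, $g$ is admissible in
\eqref{arnold} and $A(g)=\Aa(\gamma)$. Any competitor of finite action in
\eqref{arnold} is a flow with plan $\gamma$. Its action is therefore at least
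$A(g)$, and in case of equality it coincides with $g$ by \eqref{graph}. This
proves \ref{i} and \ref{ii}.

For \ref{iii}, the pairs $(g,g^n)$ on $(D,\lambda)$ are tight. Each limit point
in law is a pair of minimizers for $\gamma$ with equal endpoints, so its two
components coincide. Consequently, $\max_t\dist(g^n,g)\to0$ in $L^2(D)$. On the
set of $x$ where this maximum is less than $1/4$, the difference $g^n-g$ is a
well-defined small vector in $\Rr^d$, also on the torus. The measure of this set
tends to $1$, and $\partial_tg^n$ is bounded in $L^2$. An integration by parts in
$t$ then shows that $\partial_tg^n\rightharpoonup\partial_tg$ weakly in $L^2$.
The convergence is strong because $\limsup A(g^n)\leq A(g)$.
\end{proof}

\subsection{An example}

The following example from \cite{Br89} shows how branching arises and why it is
unstable. Let $D=[0,1]$, let $(\sigma_1,\sigma_2,\sigma_3)$ be uniform on the
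unit sphere of $\Rr^3$, and set
\[
\bX(t)=\tfrac12\big(1+\sigma_1\cos\pi t+\sigma_2\sin\pi t\big).
\]
This flow is a minimizer, and $\bX(1)=1-\bX(0)$. Changing the sign of $\sigma_2$
changes the path but not its endpoints, so the plan has positive branching. On
the other hand, for $0<s<1$, the pair $(\bX(0),\bX(s))$ determines the path.
Thus, an arbitrarily small random displacement of the terminal point can record
the choice of the branch.

\section{Semiconcavity and collisions of trajectories}
\label{collisions}

\subsection{Random translations}

For $x\in D$ and $z\in\Rr^d$, set $x\oplus z=x+z$ on the torus and
$x\oplus z=\Pi(x+z)$ on the cube. We call a random vector \emph{symmetric} if its
law is unchanged when any one coordinate changes sign. Let $W,W'$ be independent
symmetric vectors. Then:
\begin{enumerate}[label=\alph*)]
\item\label{T1} $\dist(x\oplus z,x\oplus z')\leq|z-z'|$.
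\item\label{T2} If $X$ has law $\lambda$ and is independent of $W$, then
$X\oplus W$ has law $\lambda$.
\item\label{T3} For each $x$, the variables $(x\oplus W)\oplus W'$ and
$x\oplus(W+W')$ have the same law.
\end{enumerate}
These properties are clear on the torus. On the cube, \ref{T1} holds because
$\Pi$ is $1$-Lipschitz. For \ref{T2}, write $\Pi(X+W)=\Pi(SX+SW)$ and note that
$SX$ is uniform modulo $2\Zz^d$ and independent of $SW$. For \ref{T3}, note that
$\Pi(z)$ differs from $z$ by sign changes and a translation in $2\Zz^d$.

If $\gamma=\Ll(X_0,X_1)$ is a plan and $W$ is symmetric and independent of
$(X_0,X_1)$, we define the plans
\[
\gamma*W=\Ll(X_0,X_1\oplus W),\qquad P_v\gamma=\gamma*(\sqrt v\,N),\quad v\geq0.
\]
Here and below, $N$ is a standard Gaussian vector in $\Rr^d$, independent of the
other variables. By \ref{T3}, $P_uP_v=P_{u+v}$. The \emph{defect} of $\gamma$ is
\begin{equation}
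\label{defect}
e_\gamma(v)=\Aa(\gamma)+\frac{d}{2}\,v-\Aa(P_v\gamma).
\end{equation}
The next lemma is the semiconcavity of $\Aa$ along random translations.

\begin{lemma}
\label{semiconcave}
Let $\bZ$ be a minimizer for $\gamma$, and let
$\bY(t)=\bZ(t)\oplus t\sqrt v\,N$. Then $\bY$ is a flow with plan $P_v\gamma$,
and
\[
0\leq A(\bY)-\Aa(P_v\gamma)\leq e_\gamma(v).
\]
\end{lemma}
\begin{proof}
By \ref{T2}, $\bY(t)$ has law $\lambda$. We have $|\bdY|\leq|\bdZ+\sqrt v N|$,
and $N$ is centered and independent of $\bZ$. Therefore,
$A(\bY)\leq\Aa(\gamma)+\frac d2v$.
\end{proof}

\subsection{The collision estimate}

In a mean-field game, optimal velocities are given by a feedback. The following
lemma is an approximate form of this fact, for particles labeled by their initial
position.

\begin{lemma}
\label{feedback}
Let $\bY$ be a flow with plan $\gamma$. There exists a Borel map
$b\colon[0,1]\times D\times D\to\Rr^d$ such that
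\[
E\int_0^1|\bdY(t)-b(t,\bY(t),\bY(0))|^2dt\leq2\big(A(\bY)-\Aa(\gamma)\big).
\]
\end{lemma}
\begin{proof}
Let $b(t,\bY(t),\bY(0))$ be the conditional expectation of $\bdY(t)$ given
$(t,\bY(t),\bY(0))$, under $dt\otimes P$. By the chain rule,
$\mu_t=\Ll(\bY(t),\bY(0))$ solves the continuity equation with the field
$B=(b,0)$. We apply \ref{R3}, after an isometric embedding in a Euclidean space
if $D$ is the torus. We obtain a random path $(\bZ(t),a)$ in $D\times D$ with
marginals $\mu_t$, where $a$ does not depend on $t$ and $\bdZ=b(t,\bZ,a)$. Since
$\mu_0$ is concentrated on the diagonal, $a=\bZ(0)$. Hence, $\bZ$ is a flow with
plan $\gamma$. By the orthogonality property of conditional expectations,
\[
2\Aa(\gamma)\leq2A(\bZ)=\int_0^1\!\!\int|b|^2d\mu_t\,dt
=2A(\bY)-E\int_0^1|\bdY-b(t,\bY,\bY(0))|^2dt.\qedhere
\]
\end{proof}

Next, we compare two minimizers. After a random translation, nearby trajectories
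visit the same points, so their velocities are close to the same feedback.

\begin{pro}
\label{crossing}
Let $\bX,\bX'$ be minimizers for $\gamma$ with $\bX(0)=\bX'(0)$ a.s., and let
$\xi(t)=\dist(\bX(t),\bX'(t))$. Then, for all $v>0$,
\[
E\int_0^1{\bf 1}_{\{\xi(t)\leq t\sqrt v\}}\,|\bdX-\bdX'|^2dt\leq32\,e_\gamma(v)+16\,d\,v .
\]
\end{pro}
\begin{proof}
Let $\bZ$ be equal to $\bX$ or $\bX'$, according to an independent fair coin.
Then $\bZ$ is a minimizer for $\gamma$. Let $\bY$ be the flow in Lemma
\ref{semiconcave}, and let $b$ be its feedback from Lemma \ref{feedback}. Since
$\bY(0)=\bX(0)$,
\begin{equation}
\label{c1}
E\int_0^1|\bdY-b(t,\bY,\bX(0))|^2dt\leq2e_\gamma(v).
\end{equation}

We extend $b$ to a map $\tilde b(t,z,a)$ defined for $z\in\Rr^d$. On the torus,
$\tilde b$ is the periodic extension. On the cube,
$\tilde b(t,z,a)=D\Pi(z)\,b(t,\Pi(z),a)$ if no coordinate of $z$ is an integer,
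and $\tilde b=0$ otherwise. Here, $D\Pi(z)$ is a diagonal matrix of signs. For
each $t>0$, the point $\bZ(t)+t\sqrt vN$ has a.s. no integer coordinate. Thus, in
both cases,
\[
|\bdY-b(t,\bY,\bX(0))|=|\bdZ+\sqrt vN-\tilde b(t,\bZ+t\sqrt vN,\bX(0))|
\qquad dt\otimes P\text{-a.e.}
\]
From \eqref{c1}, we get
\[
J:=E\int_0^1|\bdZ-\tilde b(t,\bZ+t\sqrt vN,\bX(0))|^2dt\leq4e_\gamma(v)+2dv.
\]

Let $G_t$ be the density of $t\sqrt vN$. Averaging over $N$ and the coin gives
\[
J=\frac12E\int_0^1\!\!\int_{\Rr^d}
\Big(|\bdX-\tilde b|^2\,G_t(z-\bX)+|\bdX'-\tilde b|^2\,G_t(z-\bX')\Big)dz\,dt,
\]
where $\tilde b=\tilde b(t,z,\bX(0))$ in both terms. On the torus, the inner
integral does not depend on the representatives of $\bX(t)$ and $\bX'(t)$ in
$\Rr^d$. We choose them at distance $\xi(t)$. Because
$|\bdX-\tilde b|^2+|\bdX'-\tilde b|^2\geq\frac12|\bdX-\bdX'|^2$,
\[
J\geq\frac14E\int_0^1|\bdX-\bdX'|^2\int_{\Rr^d}\min\{G_t(z-\bX),G_t(z-\bX')\}\,dz\,dt.
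\]
The last integral in $z$ equals $2P\big(N_1\geq\xi(t)/(2t\sqrt v)\big)$. If
$\xi(t)\leq t\sqrt v$, it is at least $2P(N_1\geq1/2)>1/2$. Hence, the expression
in the statement is at most $8J$.
\end{proof}

Proposition \ref{crossing} takes the place of a Lipschitz bound on the feedback.
It holds only on average and for one scale at a time, so Gronwall's inequality
does not apply. However, two trajectories that separate and also meet must pass
through every small scale, and the total time available is at most $1$. For
$w\in(0,1]$ and $n\geq1$, set
\begin{equation}
\label{sigma}
v_k=4^{-k}w,\qquad
\Sigma(\gamma,w,n)=\frac1{n^2}\sum_{k=0}^{n-1}\Big(1+\frac{e_\gamma(v_k)}{v_k}\Big).
\end{equation}

\begin{pro}
\label{nocollision}
Let $\bX,\bX'$ and $\xi$ be as in Proposition \ref{crossing}. For all
$\tau\in(0,1)$, $w\in(0,1]$ and $n\geq1$,
\begin{equation}
\label{prob}
P\Big(\min_{[\tau,1]}\xi=0\ \text{ and }\ \max_{[\tau,1]}\xi>\sqrt w\Big)
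\leq\frac{C}{\tau^2}\,\Sigma(\gamma,w,n).
\end{equation}
Consequently, every plan satisfies
\begin{equation}
\label{Bbound}
\Bb(\gamma)\leq C\sqrt\tau+\sqrt w+\frac{C}{\tau^2}\,\Sigma(\gamma,w,n).
\end{equation}
\end{pro}
\begin{proof}
The function $\xi$ is absolutely continuous, and $|\dot\xi|\leq|\bdX-\bdX'|$.
Consider the disjoint random sets
\[
I_k=\Big\{t\in[\tau,1]:\ \tfrac12\tau\sqrt{v_k}<\xi(t)\leq\tau\sqrt{v_k}\Big\},
\qquad 0\leq k<n.
\]
On the event in \eqref{prob}, $\xi$ takes all the values in $[0,\sqrt w]$ during
$[\tau,1]$. Therefore, $\int_{I_k}|\dot\xi|\,dt\geq\frac12\tau\sqrt{v_k}$ for each
$k$. Since $\sum_k|I_k|\leq1$, the Cauchy--Schwarz inequality yields, on this
event,
\[
\frac{n^2\tau^2}{4}\leq\Big(\sum_{k=0}^{n-1}\int_{I_k}\frac{|\dot\xi|}{\sqrt{v_k}}\,dt\Big)^2
\leq\sum_{k=0}^{n-1}\frac1{v_k}\int_{I_k}|\bdX-\bdX'|^2dt.
\]
On $I_k$, we have $\xi(t)\leq t\sqrt{v_k}$. Taking expectations and using
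Proposition \ref{crossing} with $v=v_k$, we obtain \eqref{prob}.

Suppose, in addition, that $\xi(1)=0$ a.s. Since $\xi\leq\sqrt d$, \eqref{prob}
gives $E\max_{[\tau,1]}\xi\leq\sqrt w+C\tau^{-2}\Sigma(\gamma,w,n)$. Moreover,
$\xi(0)=0$, so by \ref{R1}
\[
E\max_{[0,\tau]}\xi\leq E\int_0^\tau\big(|\bdX|+|\bdX'|\big)dt
\leq2\sqrt{2\tau\Aa(\gamma)}\leq C\sqrt\tau .
\]
The sum of the two bounds is \eqref{Bbound}.
\end{proof}

\section{Existence of minimizing geodesics}
\label{exist}

We now show that a small random translation of the terminal point removes almost
all branching. To treat $\Hh$, we need the translation to be bounded, so we
truncate a Gaussian vector. For variances up to $w$, the truncation error is
exponentially small in $1/w$. This leaves a number of dyadic scales of order
$1/w$, which is just enough.

\begin{pro}
\label{perturb}
For every plan $\gamma_0$ and all $\epsilon,\delta>0$, there exists a symmetric
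random vector $H$ with values in $[-\delta,\delta]^d$ such that
$\Bb(\gamma_0*H)<\epsilon$.
\end{pro}
\begin{proof}
Let
\[
m(u)=\Aa(P_u\gamma_0)-\frac d2\,u,\qquad u\geq0.
\]
By the semigroup property and Lemma \ref{semiconcave},
$m(u)-m(u+v)=e_{P_u\gamma_0}(v)\geq0$. Thus, $m$ is nonincreasing. By \ref{T1}
and \ref{R2}, it is continuous. Set
\[
c=\frac{\beta\delta^2}{8\log4},\qquad n=\lfloor c/w\rfloor,
\]
where $0<w<\min\{c,1\}$ will be chosen at the end, and let $v_k$ be as in
\eqref{sigma}.

First, we choose the variance. For $0<v\leq w$,
\[
\int_0^w\big(m(u)-m(u+v)\big)du=\int_0^vm(u)\,du-\int_w^{w+v}m(u)\,du
\leq v\big(m(0)-m(2w)\big).
\]
We divide by $v$ and sum over $v=v_0,\dots,v_{n-1}$. It follows that there exists
$u\in(0,w]$ with
\begin{equation}
\label{goodu}
\sum_{k=0}^{n-1}\frac{m(u)-m(u+v_k)}{v_k}\leq\frac nw\big(m(0)-m(2w)\big).
\end{equation}

Next, we truncate. Let $H$ be the point of $[-\delta,\delta]^d$ closest to
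$\sqrt uN$, and let $\gamma=\gamma_0*H$. The vector $H$ is symmetric. The bound
$P(|\sqrt uN_1|>\delta+r)\leq2e^{-(\delta^2+r^2)/(2u)}$ gives
\[
E|H-\sqrt uN|^2\leq d\int_0^\infty4r\,e^{-(\delta^2+r^2)/(2u)}dr
=4du\,e^{-\delta^2/(2u)}\leq4d\,e^{-\delta^2/(2w)}.
\]
Let $N'$ be an independent copy of $N$. By \ref{T3}, for every $v\geq0$,
\[
P_v\gamma=\gamma_0*(H+\sqrt vN'),\qquad
P_{u+v}\gamma_0=\gamma_0*(\sqrt uN+\sqrt vN').
\]
By \ref{T1}, the $W_2$ distance between these plans is at most
$2\sqrt d\,e^{-\delta^2/(4w)}$. We apply \ref{R2} to them, for $v=0$ and for
$v=v_k$, and obtain
\[
e_\gamma(v_k)\leq m(u)-m(u+v_k)+Ce^{-\beta\delta^2/(4w)}.
\]
By the choice of $n$, we have
$1/v_k\leq4^n/w\leq w^{-1}e^{\beta\delta^2/(8w)}$ for $k<n$. Together with
\eqref{goodu}, this yields
\begin{equation}
\label{Sigmabound}
\Sigma(\gamma,w,n)\leq\frac{1+Cw^{-1}e^{-\beta\delta^2/(8w)}}{n}
+\frac{m(0)-m(2w)}{nw}.
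\end{equation}

As $w\to0$, we have $n\to\infty$, $nw\to c>0$ and $m(2w)\to m(0)$. Hence, the
right-hand side of \eqref{Sigmabound} tends to $0$. In \eqref{Bbound}, we first
fix $\tau$ with $C\sqrt\tau<\epsilon/2$ and then take $w$ small. This gives
$\Bb(\gamma)<\epsilon$.
\end{proof}

It remains to replace the random translation by a map.

\begin{lemma}
\label{approx}
Let $\Yy$ be as in Theorem \ref{main} and $\rho>0$. Let
$\kappa=\lambda(dy)\kappa_y(dz)$ be a plan concentrated on
$\{\dist(y,z)\leq\rho\}$. There exist $k_n\in\Yy$, with
$\dist(k_n(y),y)\leq2\rho$ a.e., such that, for all $g_0,g_1\in\Ss$,
\[
\Ll(g_0,k_n\circ g_1)\to\int_D\delta_{g_0(x)}\otimes\kappa_{g_1(x)}\,dx .
\]
\end{lemma}

\begin{remark}
The density of maps among plans is classical, see \cite{BG}. Because we also need
the bound on the displacement, we include a proof in the Appendix.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
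For $\epsilon>0$, let
\[
U_\epsilon=\{g_1\in\Yy:\ \Bb(\Ll(g_0,g_1))<\epsilon\}.
\]
The map $g_1\mapsto\Ll(g_0,g_1)$ is continuous on $\Yy$. By Lemma \ref{usc},
$U_\epsilon$ is open.

To prove that $U_\epsilon$ is dense, fix $g_1\in\Yy$ and $\delta>0$. Let $H$ be
given by Proposition \ref{perturb} for $\gamma_0=\Ll(g_0,g_1)$. We apply Lemma
\ref{approx} with $\kappa_y=\Ll(y\oplus H)$ and $\rho=\delta\sqrt d$, which is
allowed by \ref{T1} and \ref{T2}. Then $k_n\circ g_1\in\Yy$ and
$\Ll(g_0,k_n\circ g_1)\to\gamma_0*H$. By Lemma \ref{usc},
$k_n\circ g_1\in U_\epsilon$ for large $n$. Finally,
$\dist(k_n\circ g_1,g_1)\leq2\delta\sqrt d$ almost everywhere, and everywhere if
$\Yy=\Hh$. Since $\delta$ is arbitrary, $U_\epsilon$ is dense.

By Baire's theorem, $\Gg=\bigcap_{j\geq1}U_{1/j}$ is a dense $G_\delta$ set. For
$g_1\in\Gg$, we have $\Bb(\Ll(g_0,g_1))=0$, and Lemma \ref{reduction} gives
\ref{i}--\ref{iii}.
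\end{proof}

\section{Restrictions and limits of minimizers}
\label{restr}

On a Riemannian manifold, a geodesic is the only shortest path up to any point
that precedes its cut point. An analogous property holds in optimal transport
\cite[Chapter 7]{Vi}. We now prove it for fluids, where it gives a criterion for
existence. For a flow $\bX$ and $s\in(0,1)$, let $\bX^s(t)=\bX(st)$, and let
$\gamma^s=\Ll(\bX(0),\bX(s))$ be the plan of $\bX^s$.

\begin{teo}
\label{prolong}
Let $\bX$ be a minimizer for a plan $\gamma$, and let $0<s<1$. Then $\bX^s$ is a
minimizer for $\gamma^s$, and $\Bb(\gamma^s)=0$. In particular, statements
\ref{i}--\ref{iii} of Theorem \ref{main} hold for all $g_0,g_1\in\Ss$ with
$\Ll(g_0,g_1)=\gamma^s$.
\end{teo}
\begin{proof}
Let $\bY$ be any flow with plan $\gamma$, and let $\bZ$ be a minimizer for
$\Ll(\bY(0),\bY(s))$. By disintegration, we can define them on one probability
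space so that $(\bZ(0),\bZ(1))=(\bY(0),\bY(s))$. The path equal to $\bZ(t/s)$ on
$[0,s]$ and to $\bY(t)$ on $[s,1]$ is a flow with plan $\gamma$. Hence,
\begin{equation}
\label{glue}
\Aa(\gamma)\leq\frac1s\,\Aa\big(\Ll(\bY(0),\bY(s))\big)+\frac12E\int_s^1|\bdY|^2dt.
\end{equation}
On the other hand,
\begin{equation}
\label{split}
\Aa(\gamma)=\frac1s\,A(\bX^s)+\frac12E\int_s^1|\bdX|^2dt.
\end{equation}
With $\bY=\bX$, these relations show that $A(\bX^s)=\Aa(\gamma^s)$.

Next, let $\zeta$ be the function that is affine on $[0,s]$ and on $[s,1]$, with
$\zeta(0)=\zeta(1)=0$ and $\zeta(s)=1$. Take
$\bY(t)=\bX(t)\oplus\zeta(t)\sqrt vN$. This is a flow with plan $\gamma$, and
$\Ll(\bY(0),\bY(s))=P_v\gamma^s$. Furthermore,
\[
E\int_s^1|\bdY|^2dt\leq E\int_s^1|\bdX|^2dt+\frac{d\,v}{1-s}.
\]
Comparing \eqref{glue} with \eqref{split}, we get
$\Aa(\gamma^s)-\Aa(P_v\gamma^s)\leq s\,d\,v/(2(1-s))$, that is,
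\begin{equation}
\label{linear}
e_{\gamma^s}(v)\leq\frac{d\,v}{2(1-s)}.
\end{equation}
Therefore, $\Sigma(\gamma^s,w,n)\to0$ as $n\to\infty$. In \eqref{Bbound}, we let
$n\to\infty$ and then $w,\tau\to0$, and we obtain $\Bb(\gamma^s)=0$. The last
claim follows from Lemma \ref{reduction}.
\end{proof}

The same estimate shows that a relaxed minimizer issued from the identity either
stays in $\Ss$ or is outside $\Ss$ at every intermediate time.

\begin{cor}
Let $\bX$ be a minimizer. If $\bX(t_0)$ is a function of $\bX(0)$ for one
$t_0\in(0,1)$, then the whole path $\bX$ is a function of $\bX(0)$.
\end{cor}
\begin{proof}
Let $\bX'$ be a conditionally independent copy of $\bX$ given $\bX(0)$. The two
paths agree a.s. at the times $0$ and $t_0$. Take $s\in(t_0,1)$ and
$\tau<t_0/s$, and apply \eqref{prob} to $\bX^s$ and $(\bX')^s$, which are
minimizers for $\gamma^s$. By \eqref{linear}, we can let $n\to\infty$ and then
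$w\to0$. Thus, $\bX=\bX'$ on $[\tau s,s]$ a.s. Letting $\tau\to0$ and $s\to1$
gives $\bX=\bX'$ a.s. Hence, the conditional law of $\bX$ given $\bX(0)$ is a
Dirac mass.
\end{proof}

Shnirelman \cite{Sh94} and Ambrosio and Figalli \cite{AF09} proved that
generalized flows in the cube are limits of paths of maps, with convergence of the
action. For a minimizer, their approximating paths are almost minimizing. They
can in fact be taken to be exact solutions of \eqref{arnold}.

\begin{teo}
\label{limit}
Let $\Gg\subset\Yy$ be the set in Theorem \ref{main} for $g_0=\id$. A flow $\bX$
is a minimizer for its plan if and only if it is the limit in law of minimizing
geodesics $g^n$ that join the identity to points of $\Gg$. In this case,
$A(g^n)\to A(\bX)$.
\end{teo}
\begin{proof}
Such geodesics are relaxed minimizers, by \ref{ii}. Thus, their limits are
minimizers by \ref{R4}, and the actions converge by \ref{R2}.

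Conversely, let $\bX$ be a minimizer and fix $s\in(0,1)$. We apply Lemma
\ref{approx} with $\kappa=\gamma^s$, $\rho=\sqrt d$ and $g_0=g_1=\id$. Since $\Gg$
is dense in $\Yy$, there exist $h_n\in\Gg$ with $\Ll(\id,h_n)\to\gamma^s$. By
Theorem \ref{prolong} and Lemma \ref{reduction}, every minimizer for $\gamma^s$
has the law of $\bX^s$. By \ref{R4}, the geodesics from $\id$ to $h_n$ converge
in law to $\bX^s$. Finally, $\bX^s\to\bX$ uniformly as $s\to1$, a.s., and a
diagonal argument ends the proof.
\end{proof}

\section{Final Remarks}
\label{final}

Theorems \ref{main} and \ref{limit} describe the relation between the two
formulations. For generic endpoints, the relaxed problem has no solutions other
than the geodesic. For arbitrary endpoints, its solutions are exactly the limits
of generic geodesics. Brenier's reflection shows that, in general, $\Gg$ cannot be
all of $\Ss$ or all of $\Hh$. We do not know whether the exceptional data are
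dense.

Our results concern the completed space $\Ss$. If the maps $g(t,\cdot)$ are
invertible for almost every $t$, then $\partial_tg\circ g^{-1}$ is a weak solution
of the Euler equations, with the pressure constructed in \cite{Br99}. Otherwise,
several particles may pass through one point with different velocities. For
$D=[0,1]$, invertibility must fail unless $g_0=g_1$, because a divergence-free
field tangent to the boundary vanishes. For $d\geq2$, we have not determined
whether generic geodesics are invertible at intermediate times. We also make no
claim about genericity in the $C^k$ topologies, $k\geq1$, or about curved
containers, where translations are not available.

\appendix

\section*{Appendix: Proof of Lemma \ref{approx}}

We use the measure-preserving Lusin theorem of Oxtoby, White and Alpern
\cite[Chapters 6 and 10]{AP}. Let $d\geq2$, and let $k\in\Ss$ be invertible up to
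null sets, with $\operatorname{ess\,sup}\dist(k(y),y)<R$. The theorem states that,
for every $\theta>0$, there exists $h\in\Hh$ such that $\sup\dist(h(y),y)<R$ and
$\lambda\{\dist(h,k)\geq\theta\}<\theta$.

\begin{proof}
Divide $D$ into cubes $Q_i$ of side $1/n$, and let
$\kappa_{ij}=\kappa(Q_i\times Q_j)$. Using hyperplanes orthogonal to the first
axis, cut each $Q_i$ into slabs $Q_{ij}$ of volume $\kappa_{ij}$. In the same way,
cut each $Q_j$ into slabs $Q'_{ij}$ of volume $\kappa_{ij}$. Both are possible
because $\kappa$ is a plan. Let $k_n$ translate $Q_{ij}$ onto $Q'_{ij}$. Then
$k_n\in\Ss$ is invertible up to null sets. For large $n$, its displacement is at
most $\rho+2\sqrt d/n<2\rho$ a.e. The plans $\Ll(\id,k_n)$ and $\kappa$ give the
same mass to each $Q_i\times Q_j$. Therefore,
\begin{equation}
\label{kn}
\Ll(\id,k_n)\to\kappa .
\end{equation}
If $\Yy=\Hh$, we replace $k_n$ by the homeomorphism given by the theorem above
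with $R=2\rho$ and $\theta=1/n$. This preserves \eqref{kn}.

Now let $g_0,g_1\in\Ss$ and $\varphi,\psi\in C(D)$. Let $\bar\varphi$ be a bounded
Borel function such that $\bar\varphi(g_1)$ is the conditional expectation of
$\varphi(g_0)$ given $g_1$. Then
\[
\int_D\varphi(g_0)\,\psi(k_n\circ g_1)\,dx=\int_D\bar\varphi(y)\,\psi(k_n(y))\,dy .
\]
We approximate $\bar\varphi$ in $L^1(D)$ by continuous functions and use
\eqref{kn}. The right-hand side converges to
\[
\int_D\bar\varphi(y)\int_D\psi\,d\kappa_y\,dy
=\int_D\varphi(g_0(x))\int_D\psi\,d\kappa_{g_1(x)}\,dx .
\]
The products $\varphi\otimes\psi$ span a dense subspace of $C(D\times D)$, so the
lemma follows.
\end{proof}

\end{document}
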